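\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\Q}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gh}{\widehat{G}}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
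\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Miyawaki's spinor $L$--function conjecture]
{Miyawaki's Spinor L-function Conjecture in All Degrees, Weights and Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F46, 11F66, 11F80}

\begin{abstract}
We prove that the spinor $L$--function of a Siegel eigenform of any degree,
weight and level splits in the way predicted by Miyawaki as soon as its
standard $L$--function does. This is obtained from the construction of a
$\GSpin$--valued Galois representation for every Siegel eigenform.
\end{abstract}
\maketitle

\section{Introduction}

In 1992 Miyawaki \cite{Mi92} computed the first Euler factors of two Siegel
cusp forms $F_{12}$ and $F_{14}$ of degree $3$. He predicted that their spinor
$L$--functions split into $L$--functions of elliptic modular forms, and he
observed that this forces a splitting of the standard $L$--functions. The
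converse is not formal. The standard $L$--function does not see the Satake
parameter $\mu_0$, and even in level one it leaves a sign open at each prime.

Ikeda \cite{Ik06} constructed lifts from degree $r$ to degree $r+2d$ with the
expected standard $L$--function. Heim \cite{He07} found the signs for the lifts
of degree $3$, and so proved that
\begin{equation}\label{heim}
L(s,F_{12})=L(s-9,\Delta)\,L(s-10,\Delta)\,L(s,\Delta\otimes g_{20}).
\end{equation}
Hayashida \cite{Ha14} treated Ikeda's lifts for $r=1$ and all $d$. For $r=0$
see Murakawa \cite{Mu02} and Schmidt \cite{Sc03}. The most general result known
to us is due to Ta\"\i bi \cite{Ta25}. He attaches $\GSpin$--valued Galois
representations to cusp forms of degree $n$, level one and weight
$k_1\ge\dots\ge k_n\ge n+1$, and this determines the signs in that range.

We prove the converse of Miyawaki's observation with no restriction on the
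degree, the weight or the level. An \emph{eigenform} is a holomorphic Siegel
modular form, possibly vector valued and not necessarily cuspidal, which is an
eigenvector of all Hecke operators prime to its level. For degree $n$ and weight
$(k_1,\dots,k_n)$ we put $w(F)=\sum k_i-n(n+1)/2$.

\begin{thmA}
Let $r,d\ge0$. Let $F$ and $g$ be eigenforms of degrees $r+2d$ and $r$ and of
arbitrary weights. Let $f$ be an elliptic newform of weight $2k$ with trivial
character, and let $N$ be a common multiple of the three levels. Assume that for
almost all primes $p$
\begin{equation}\label{st}
L_p(s,F,st)=L_p(s,g,st)\prod_{i=1}^{2d}L_p(s+k+d-i,f).
\end{equation}
Then $t=\frac12\big(w(F)-w(g)-d(2k-1)\big)$ is an integer, and there is a
Dirichlet character $\chi$, unramified outside $N$, such that for every prime
$p\nmid N$
\begin{equation}\label{sp}
L_p(s,F)=\prod_{m=0}^{d}\ \prod_{j\in\Z}
L_p\big(s-t-j,\;g\otimes\Sym^m f\otimes\chi\big)^{b(m,j)} .
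\end{equation}
In particular $\chi=1$ if $N=1$.
\end{thmA}

On the right side of (\ref{sp}) the form $g$ enters through its $2^r$ spinor
parameters. The exponents are given by
$$
\sum_j b(m,j)\,q^j=e_{d-m}-q^{2k-1}e_{d-m-2},
$$
where $e_i$ is the $i$-th elementary symmetric function of
$q^{k-d},q^{k-d+1},\dots,q^{k+d-1}$ and $e_i=0$ for $i<0$. For $r=0$ we take
$g=1$, with spinor parameter $1$. The character $\chi$ cannot be avoided, since
a twist of $F$ has the same standard $L$--function as $F$.

No construction of $F$ from $f$ and $g$ is assumed. Its place is taken by the
following result.

\begin{thmB}
Let $F$ be an eigenform of degree $n$, level $N$ and arbitrary weight. For every
prime $\ell$ and every isomorphism $\C\simeq\Qb$ there is a continuous
semisimple representation
$$
\rho_F:\mathrm{Gal}(\overline\Q/\Q)\longrightarrow\GSpin_{2n+1}(\Qb),
$$
unramified outside $N\ell$, such that for all $p\nmid N\ell$ the semisimple part
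of $\rho_F(\Fr_p)$ lies in the Satake class of $F$ at $p$.
\end{thmB}

Here $\Fr_p$ is the geometric Frobenius. Besides Ta\"\i bi's theorem, such
representations were known in general degree for cohomological cusp forms with a
Steinberg component, by Kret and Shin \cite{KS23}. That hypothesis excludes all
Miyawaki lifts. We show that every eigenform can nevertheless be interpolated
$\ell$-adically by forms which are Steinberg at $\ell$, and we deduce Theorem~B
from their theorem. Like \cite{KS23} and \cite{Ta25}, our results therefore rest
on Arthur's classification \cite{Ar13}, and they share its dependence on the
stabilization of the twisted trace formula. We do not use \cite{Ta25}.

\section{Supersingular points and Steinberg forms}

Let $G=\GSp_n$ be the group of symplectic similitudes of size $2n$. Its dual
group is $\Gh=\GSpin_{2n+1}$. A semisimple class $c$ of $\Gh$ is given by
parameters $(\mu_0;\mu_1,\dots,\mu_n)$, up to permutations of
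$\mu_1,\dots,\mu_n$ and the substitutions
$(\mu_0,\mu_i)\mapsto(\mu_0\mu_i,\mu_i^{-1})$. The centre $\GL_1$ acts on
$\mu_0$. The image of $c$ in $\SO_{2n+1}$ has the eigenvalues
$1,\mu_1^{\pm1},\dots,\mu_n^{\pm1}$. The spinor norm and the trace in the
faithful representation $\spin$ are
$$
\mathcal N(c)=\mu_0^2\mu_1\cdots\mu_n,\qquad
\tr\spin(c)=\mu_0\prod_{i=1}^n(1+\mu_i).
$$
Hence two classes with the same norm and the same image in $\SO_{2n+1}$ differ
at most by a sign, and
\begin{equation}\label{sign}
c=-c\quad\Longleftrightarrow\quad\tr\spin(c)=0 .
\end{equation}

Forms of level $N$ are viewed as automorphic forms on $G(\A)$, invariant under
the principal congruence subgroup of level $N$ in $G(\widehat\Z)$. An eigenform
$F$ has Satake classes $c_p(F)$ for $p\nmid N$. We use the classical
normalization, in which $\mathcal N(c_p(F))=\omega(p)p^{w(F)}$ for a Dirichlet
character $\omega$, and
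$$
L_p(s,F)=\det\big(1-p^{-s}\spin c_p(F)\big)^{-1}.
$$
The Hecke eigenvalues of $F$ lie in a number field.

For $n\le1$ Theorem~B is classical (Deligne, Deligne--Serre). So let $n\ge2$,
and identify $\C$ with $\Qb$. Let $E$ be a sufficiently large finite extension
of $\Q_\ell$, with ring of integers $\OO$. Let $\mathcal H$ be the tensor
product of the spherical Hecke algebras over $\OO$ at the primes $p\nmid N\ell$.
For a character $\theta:\mathcal H\to\Qb$ let $c_p(\theta)$ be $p^{n(n+1)/4}$
times the class given by the normalized Satake isomorphism. With this twist,
\begin{equation}\label{satake}
\tr\sigma(c_p(\theta))=\theta(h_{\sigma,p})
\end{equation}
for each algebraic representation $\sigma$ of $\Gh$, where
$h_{\sigma,p}\in\mathcal H$ does not depend on $\theta$ \cite{Gr98}.

Let $\Gamma$ be the Galois group of the maximal extension of $\Q$ unramified
outside $N\ell\infty$. We call $\theta$ \emph{Galois} if there is a continuous
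semisimple $\rho:\Gamma\to\Gh(\Qb)$ with $\rho(\Fr_p)_{ss}\in c_p(\theta)$ for
all $p\nmid N\ell$. This property is preserved when the classes are twisted by a
character of $\Gamma$. It is also preserved when they are inverted, since
$c^{-1}=\mathcal N(c)^{-1}c$.

\subsection*{Passage to a definite group}
Let $A_0$ be the $n$-th power of a supersingular elliptic curve over
$\overline{\mathbb F}_\ell$, with the product polarization. Let $G'$ be the
$\Q$-group of its quasi-isogenies which preserve the polarization up to a
scalar. This is the inner form $\mathrm{GU}_n(D)$ of $G$, where $D$ is the
quaternion algebra ramified at $\ell$ and $\infty$. We assume that $E$ splits
$D$. A level structure on $A_0$ identifies $G'(\A_f^\ell)$ with $G(\A_f^\ell)$.
The group $J=G'(\Q_\ell)$ acts by quasi-isogenies on
$\mathbb X=A_0[\ell^\infty]$.

Let $K^\ell\subset G(\A_f^\ell)$ be the prime-to-$\ell$ part of the level of
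$F$. Put
$$
X=G'(\Q)\backslash G'(\A_f)/K^\ell,\qquad C=C(X,E),
$$
the Banach space of continuous functions. Since $G'(\R)$ is compact modulo its
split centre, every small compact open subgroup of $J$ acts on $X$ freely and
with finitely many orbits. Let $\T$ be the inverse limit of the images of
$\mathcal H$ in the finite rings $\End C(X/U,\OO/\ell^m)$, for $U\subset J$
compact open and $m\ge1$. The ring $\T$ is compact. It acts faithfully on $C$
and commutes with $J$, and $T\mapsto T\varphi$ is continuous for each
$\varphi\in C$. So the character of $\mathcal H$ on any eigenvector in
$C\otimes_E\Qb$ extends continuously to $\T$.

Let $\ell^a$ be the power of $\ell$ in $N$. Algebraically, each coordinate of
$F$ is a function of quadruples $(A,\eta,e,b)$. Here $A$ is a principally
polarized abelian variety, $\eta$ and $e$ are level structures of levels
$K^\ell$ and $\ell^a$, both symplectic up to a scalar, and $b$ is a basis of
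$\mathrm{Lie}\,A$ \cite{FC90}. We may take $F$ defined over $E$. The algebra
$\mathcal H$ acts by summing over prime-to-$\ell$ quasi-isogenies, along which
$e$ and $b$ are transported. Let $\theta_F$ be its character on $F$. The norm of
$c_p(\theta_F)$ is a root of unity times $p^{\pm\sum k_i+n(n+1)/2}$, and this
exponent has the parity of $w(F)$. Thus $c_p(F)$ differs from $c_p(\theta_F)$,
or from its inverse, by a fixed integral power of $p$. We have to prove that
$\theta_F$ is Galois.

\begin{lemma}\label{JL}
The character $\theta_F$ occurs on a non-zero vector of $C$.
\end{lemma}

\begin{proof}
Let $R$ be the ring of integers in a finite extension $L\supset E$ of the
completed maximal unramified extension of $\Q_\ell$. Choose a polarized lift
$\tilde A_0$ of $A_0$ to $R$, a level structure $e$ on its generic fibre, and a
basis $b$ of its Lie algebra. Both $e$ and $b$ are structures on the
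$\ell$-divisible group $\mathbb G=\tilde A_0[\ell^\infty]$.

An element $x\in G'(\A_f)$ determines an abelian variety $A_x$ with a
quasi-isogeny $u:A_x\to A_0$, by the condition that $\eta_x=u^{-1}x^\ell$ and
$i_x=u^{-1}x_\ell$ be isomorphisms onto the prime-to-$\ell$ Tate module and onto
the $\ell$-divisible group of $A_x$. A positive rational multiple of the pulled
back polarization is principal. The triple $(A_x,\eta_x,i_x)$ depends only on
$G'(\Q)x$. By the Serre--Tate theorem \cite{Ka81}, the pair $(\mathbb G,i_x)$
defines a lift $\tilde A_x$ with $\ell$-divisible group $\mathbb G$. The
polarization lifts, because on $\mathbb X$ it is a unit multiple of the given
one. For a coordinate of $F$, again written $F$, put
$$
\varphi(x)=F(\tilde A_x,\eta_x,e,b).
$$
A prime-to-$\ell$ quasi-isogeny which respects the maps $i_x$ lifts to the
$\tilde A_x$ and respects $e$ and $b$. Hence $\mathcal H$ acts on $\varphi$ by
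$\theta_F$.

Next we show that $\varphi$ is continuous. Allow $e$ to be any homomorphism
$(\Z/\ell^a)^{2n}\to A[\ell^a]$, and shrink $K^\ell$ for the moment. Then the
quadruples are classified by a scheme $\mathcal Y$ of finite type over $\OO$. In
its generic fibre the locus where $e$ is a level structure is open and closed.
Extend $F$ by zero. Then $\ell^cF$ is a regular function on $\mathcal Y$ for
some $c$. Fix $m$. By Drinfeld's rigidity lemma \cite[\S1.1]{Ka81} there is an
$M$ such that $\ell^M\End(\mathbb X)$ lifts to $\End(\mathbb G_{R/\ell^m})$. An
element $y$ of $J$ in $1+\ell^{M+m+a}\End(\mathbb X)$ therefore lifts to an
automorphism of $\mathbb G_{R/\ell^m}$ which fixes $e$ and $b$. So $x$ and $xy$
give the same point of $\mathcal Y(R/\ell^m)$, and
$\varphi(xy)\equiv\varphi(x)$ modulo $\ell^{m-c}$.

The lifts $\tilde A_0$ fill a polydisc of full dimension in the moduli space of
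principally polarized abelian varieties, which is geometrically irreducible. So
as $L$, $\tilde A_0$, $\eta$, $e$ and $b$ vary, the quadruples
$(\tilde A_0,\eta,e,b)$ are Zariski dense in the domain of $F$. Each $\eta$ has
the form $\eta_x$ with $x\in G(\widehat\Z^\ell)$. Hence the choices can be made
so that $\varphi\ne0$. Finally we compose $\varphi$ with a suitable continuous
$E$-linear map $L\to E$.
\end{proof}

\subsection*{Growth in the weight}
Put $H=G'/\{\pm1\}$. For a compact open subgroup $K$ of $H(\Q_\ell)$ let
$\Lambda(K)=E\otimes_\OO\OO[[K]]$ be the algebra of bounded measures. It is
Noetherian. Choose a split model of $H$ over $\OO$. Let $U\subset H(\Q_\ell)$ be
a uniform open subgroup whose elements are congruent to $1$ modulo $\ell^3$ in
this model. By Lazard, $\Lambda(U)$ is a Noetherian domain. We write $\rk$ for
the rank over it.

\begin{lemma}\label{kernel}
Let $0\ne\delta\in\Lambda(U)$. There is a sequence $V_1,V_2,\dots$ of
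irreducible algebraic representations of $H_E$ with $\dim V_\nu\to\infty$ and
$$
\dim\ker(\delta\mid V_\nu)=o(\dim V_\nu).
$$
\end{lemma}

\begin{proof}
Polynomial functions are dense in $C(U,E)$. Hence $\delta$ is non-zero on the
irreducible representation $V(\lambda_0)$ of some highest weight $\lambda_0$.

Let $x=(x_1,\dots,x_{n^2})$ be root coordinates on the big cell of the flag
variety. By the Borel--Weil theorem each $V(\lambda)$ is a space of polynomials
in $x$, on which $u\in U$ acts by
$$
(uv)(x)=\lambda(\tau_u(x))\;v\big(x+\ell^3h_u(x)\big).
$$
Here $h_u$ has entries in the ring $\OO\langle x\rangle$ of restricted power
series, and $\tau_u$ is a point of the maximal torus over this ring, congruent
to $1$ modulo $\ell^3$. Both are continuous in $u$ and independent of $\lambda$.
By Taylor's formula $\delta$ acts on $V(\lambda)$ as
$$
\sum_\alpha c_{\alpha,\lambda}(x)\,(\ell\partial)^\alpha,\qquad
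c_{\alpha,\lambda}=\frac{\ell^{2|\alpha|}}{\alpha!}
\int_U\lambda(\tau_u)\,h_u^\alpha\,d\delta(u).
$$
The Gauss norms of the $c_{\alpha,\lambda}$ are $O(|\ell|^{|\alpha|})$. Scale
$\delta$ so that the largest of them is $1$ for $\lambda=\lambda_0$. Let $\beta$
be the sum of the positive roots, and put
$$
\lambda_\nu=\lambda_0+\nu\ell^M\beta,\qquad V_\nu=V(\lambda_\nu).
$$
If $M$ is large, then $c_{\alpha,\lambda_\nu}$ and $c_{\alpha,\lambda_0}$ have
the same reduction $\bar c_\alpha$ for all $\alpha$ and $\nu$. After an
unramified extension of scalars and an integral translation of $x$, we may
assume that the polynomial $Q(\xi)=\sum_\alpha\bar c_\alpha(0)\xi^\alpha$ over
the residue field $\mathbb F$ is not zero.

Now use the lattice with basis $v_\gamma=x^\gamma/(\gamma!\,\ell^{|\gamma|})$.
With $\epsilon_i$ the $i$-th unit vector we have
$$
\ell\partial_i\,v_\gamma=v_{\gamma-\epsilon_i},\qquad
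x_i\,v_\gamma=\ell(\gamma_i+1)\,v_{\gamma+\epsilon_i},
$$
where $v_{\gamma-\epsilon_i}=0$ if $\gamma_i=0$. So our operator maps the
lattice into its completion, and each $x_i$ reduces to zero. On polynomials of
degree at most $R$, the reduced operator is the transpose of multiplication by
$Q$ on $\mathbb F[\xi]/(\xi)^{R+1}$. Its kernel has dimension $O(R^{n^2-1})$.
The same bound follows for the kernel in characteristic zero, uniformly in
$\nu$.

The degree of a polynomial in $V_\nu$ is at most the height of the difference
between the highest and the lowest weight, which is $O(\nu)$. On the other hand
$\dim V_\nu\gg\nu^{n^2}$ by Weyl's dimension formula.
\end{proof}

\begin{lemma}\label{rank}
Let finitely many pairs $(K,M)$ be given, where $K\supset U$ is a compact open
subgroup of $H(\Q_\ell)$ with no non-trivial finite normal subgroup, and $M$ is
a finitely generated $\Lambda(K)$-module. There are irreducible algebraic
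representations $V_\nu$ of $H_E$ with $\dim V_\nu\to\infty$ such that for each
pair
$$
\lim_{\nu\to\infty}\frac{\dim\Hom_{\Lambda(K)}(M,V_\nu)}{\dim V_\nu}
=\frac{\rk M}{[K:U]} .
$$
\end{lemma}

\begin{proof}
By \cite[Theorem A]{AB07} the completed group ring of such a $K$ over the
residue field of $E$ is prime. Hence $\Lambda(K)$ is prime, and by Goldie's
theorem its ring of fractions is simple Artinian. Over that ring some power
$M^a$, with $a\ge1$, becomes free, say of rank $b$. Clearing denominators gives
two maps
$$
\Lambda(K)^b\to M^a,\qquad M^a\to\Lambda(K)^b
$$
which become isomorphisms over the ring of fractions. For a regular element $z$
the module $\Lambda(K)/\Lambda(K)z$ has rank $0$. So the cokernels $M_1$, $M_2$
of the two maps have rank $0$, and $a\rk M=b\,[K:U]$. For every $V$ we get
$$
\big|a\dim\Hom_{\Lambda(K)}(M,V)-b\dim V\big|
\le\dim\Hom_{\Lambda(U)}(M_1\oplus M_2,V).
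$$
The module $M_1\oplus M_2$ is a quotient of a finite sum of modules
$\Lambda(U)/\Lambda(U)\delta_i$ with $\delta_i\ne0$. Hence the right side is at
most $\sum_i\dim\ker(\delta_i\mid V)$. Let $\delta\neq0$ be the product of the
$\delta_i$ for all the pairs. On $V$ the rank of $\delta$ is at most the rank of
each $\delta_i$, so it suffices to apply Lemma~\ref{kernel} to $\delta$.
\end{proof}

\subsection*{Density of Steinberg forms}
For an algebraic representation $V$ of $G'_E$ put
$$
\mathcal A(V)=\varinjlim_{K\subset J}\Hom_K(V,C)\otimes_E\Qb .
$$
As a module for $\mathcal H$ and $J$, this is the space of classical automorphic
forms on $G'$ of tame level $K^\ell$ and weight $V$ (see \cite{Gr99}). It is
semisimple and admissible. Let $J^1\subset J$ be the kernel of the similitude.
It is the group of points of a simply connected almost simple group of rank
$[n/2]\ge1$, and it acts unitarily on $\mathcal A(V)$.

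If $V$ has no one-dimensional constituent, then
\begin{equation}\label{notriv}
\mathcal A(V)^{J^1}=0 .
\end{equation}
Indeed, the image of a $J^1$-map $V\to C$ is an algebraic representation with an
invariant norm, so the non-compact group $J^1$ acts trivially on it.

A character of $\T$ is called \emph{Steinberg} if it belongs to an automorphic
representation in some $\mathcal A(V)$, with $V$ irreducible and $\dim V>1$,
whose component at $\ell$ is a twist of the Steinberg representation of $J$.

\begin{theorem}\label{dense}
For every $0\ne T\in\T$ there is a Steinberg character $\theta$ with
$\theta(T)\ne0$.
\end{theorem}

\begin{proof}
Let $\sigma$ run through the faces of a chamber in the building of $J^1$, and
let $J^1_\sigma$ be their stabilizers. For an admissible representation $W$ of
$J^1$ put
$$
\mathrm{EP}(W)=\sum_\sigma(-1)^{\dim\sigma}\dim W^{J^1_\sigma}.
$$
We use two known facts. By Casselman's theorem, the only irreducible unitary
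representations with $\mathrm{EP}\ne0$ are the trivial and the Steinberg
representation (see \cite[\S2]{Ko88}). By Serre \cite[\S3]{Se71},
\begin{equation}\label{serre}
\sum_\sigma(-1)^{\dim\sigma}\,\mathrm{vol}(J^1_\sigma)^{-1}\ne0 .
\end{equation}

Let $Z=1+\ell^2\Z_\ell$ in the centre of $J$, and put
$K_\sigma=(J^1_\sigma\times Z)/\{\pm1\}$. This is a compact open subgroup of
$H(\Q_\ell)$. A finite normal subgroup of $K_\sigma$ commutes with an open
subgroup, so it is central in $H$. It therefore lies in $Z$ and is trivial. We
take $U$ inside all $K_\sigma$, and so small that it lifts to a subgroup of $J$
acting freely on $X$.

Let $S$ be the sum of the trivial and the standard representation of $G'_E$. Let
$B$ be the subspace of $C\otimes S^\vee$ fixed by $-1\in J$. Both signs of $-1$
occur in $S$, so $T$ is not zero on $B$. The continuous dual $P$ of $B$ is a
module over each $\Lambda(K_\sigma)$. Over $\Lambda(U)$ it is a direct summand
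of a free module of finite rank. Hence its non-zero submodule $TP$ has positive
rank.

Apply Lemma~\ref{rank} to all pairs $(K_\sigma,P)$ and $(K_\sigma,P/TP)$. By
duality
$$
\Hom_{\Lambda(K_\sigma)}(P,V_\nu)=\Hom_{J^1_\sigma Z}(V_\nu^\vee\otimes S,C),
$$
and the kernel of $T$ on this space is $\Hom_{\Lambda(K_\sigma)}(P/TP,V_\nu)$.
For $W_\nu=T\mathcal A(V_\nu^\vee\otimes S)^Z$ we obtain
$$
\lim_{\nu\to\infty}\frac{\mathrm{EP}(W_\nu)}{\dim V_\nu}
=\rk(TP)\sum_\sigma\frac{(-1)^{\dim\sigma}}{[K_\sigma:U]} .
$$
By (\ref{serre}) this is not zero. For large $\nu$ the representation
$V_\nu^\vee\otimes S$ has no one-dimensional constituent. So by (\ref{notriv})
the space $W_\nu$ contains the Steinberg representation of $J^1$. An irreducible
representation of $J$ which contains it is a twist of the Steinberg
representation of $J$. Since $\T$ acts by a character on each automorphic
representation, and $W_\nu$ lies in the image of $T$, the theorem follows.
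\end{proof}

\subsection*{Galois representations}
We quote the theorem of Kret and Shin \cite[Theorem A]{KS23} in the form that we
need. Let $\pi$ be a cohomological cuspidal representation of $G(\A)$ which is a
twist of the Steinberg representation at some prime, and normalize its Satake
classes $c_p$ as above. Then there is a continuous semisimple
$\rho:\mathrm{Gal}(\overline\Q/\Q)\to\Gh(\Qb)$ with the following properties.
\begin{enumerate}
\item[(i)] At each odd prime $p\ne\ell$ where $\pi$ is unramified, $\rho$ is
unramified and $\rho(\Fr_p)_{ss}\in c_p$.
\item[(ii)] The projection of $\rho$ to $\SO_{2n+1}$ is the representation
attached to the restriction of $\pi$ to the symplectic group, and
$\mathcal N\circ\rho$ is given by the central character. These two match $c_p$
at every prime $p\ne\ell$ where $\pi$ is unramified.
\end{enumerate}

\begin{lemma}\label{stgal}
Every Steinberg character $\theta$ is Galois.
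\end{lemma}

\begin{proof}
Let $\theta$ come from $\mathcal A(V)$. After a twist by a Dirichlet character
of $\ell$-power conductor, its component at $\ell$ is an unramified twist of the
Steinberg representation.

We recall the comparison of trace formulas from \cite{Ko88} and
\cite[\S6, Appendix A]{KS23}. Let $\phi$ and $\phi'$ be the Euler--Poincar\'e
functions of $G(\Q_\ell)$ and $J$, restricted to the elements whose similitude
is a unit. Among the essentially unitary representations they detect only the
unramified twists of the trivial and of the Steinberg representation, and their
traces do not depend on the twist. Up to a constant they have matching stable
orbital integrals. They annihilate all unstable terms in the prestabilized
elliptic trace formula. It follows that
$$
I(h)=\tr\big(h\phi'\mid\mathcal A(V)\big)=\sum_{\theta'}a(\theta')\,\theta'(h)
\qquad(h\in\mathcal H)
$$
agrees, up to non-zero constants, with the stable elliptic term of the trace
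formula of $G$ at $h\phi\phi_\infty$, and with the trace of this function on the
discrete spectrum. Here $\phi_\infty$ is the Euler--Poincar\'e function of
weight $V$. The sum is finite and contains $\theta$. By (\ref{notriv}) all
$a(\theta')$ have the same sign. By linear independence of characters, each
$\theta'$ belongs to a cohomological cuspidal representation of $G(\A)$ which is
a twist of the Steinberg representation at $\ell$ and is unramified outside
$N\ell$. The theorem of Kret and Shin gives a representation $\rho$ for
$\theta$.

It remains to treat $p=2$ when $N\ell$ is odd. Let $H^*_c$ be the virtual
$\ell$-adic cohomology with compact support and weight $V$ of the Siegel variety
of tame level $K^\ell$ and Iwahori level at $\ell$. It is unramified outside
$N\ell$ \cite{FC90}. Kottwitz's count of points \cite[\S19]{Ko92} holds for
Siegel varieties at all $p\nmid N\ell$, including $p=2$. By Deligne's conjecture
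(Pink, Fujiwara) it computes the traces of large powers of Frobenius. In its
prestabilized form \cite[\S4]{Ko90} the function $\phi$ again removes the
unstable terms. The fundamental lemma for stable base change \cite{Cl90}
identifies what is left with the stable elliptic term above. So if $h$ has
trivial component at $p$ and $j$ is large, then
\begin{equation}\label{LK}
\tr\big(\Fr_p^j\,h\phi\mid H_c^*\big)
=c\sum_{\theta'}a(\theta')\,\theta'(h)\,\tr\spin\big(c_p(\theta')^j\big),
\end{equation}
where $c\ne0$ does not depend on $p$, $j$ or $h$. (Depending on the sign
conventions, the Galois action has to be dualized and Tate twisted, in the same
way for all $p$.) Both sides are linear combinations of $j$-th powers of
non-zero numbers, so (\ref{LK}) also holds for $j=1$.

Let $\Theta$ be the set of those $\theta'$ which agree with $\theta$ at all odd
primes. Choose $h\in\mathcal H\otimes\Qb$, with trivial component at $2$, such
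that $\theta'(h)$ is $1$ on $\Theta$ and $0$ on the other terms of the sum. Put
$a=\sum_\Theta a(\theta')\ne0$. By (i), (\ref{LK}) and Chebotarev's theorem,
$$
\tr(\gamma\,h\phi\mid H^*_c)=c\,a\,\tr\spin\rho(\gamma)
$$
for all $\gamma$. Hence every constituent of $\spin\circ\rho$ occurs in the
cohomology, and $\rho$ is unramified at $2$. Let $s$ be the class of
$\rho(\Fr_2)_{ss}$. By (ii), applied to each $\theta'\in\Theta$, we have
$c_2(\theta')=\varepsilon(\theta')s$ with $\varepsilon(\theta')=\pm1$. Now
(\ref{LK}) for $p=2$ gives
$$
\tr\spin(s)\sum_{\Theta}a(\theta')\big(1-\varepsilon(\theta')\big)=0 .
$$
So either all signs are $+1$, or $s=-s$ by (\ref{sign}). In both cases
$c_2(\theta)=s$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\theta$ run through the Steinberg characters, and let $\rho_\theta$ be
given by Lemma~\ref{stgal}. By Theorem~\ref{dense} the compact ring $\T$ is a
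closed subring of $\prod_\theta\Qb$. For an algebraic representation $\sigma$ of
$\Gh$ the map $\gamma\mapsto(\tr\sigma\rho_\theta(\gamma))_\theta$ is continuous
on $\Gamma$. By (\ref{satake}) it sends $\Fr_p$ to $h_{\sigma,p}$. By
Chebotarev's theorem all its values lie in $\T$.

Let $\T'$ be the subalgebra of $\prod_\theta\Qb$ generated by $\T[1/\ell]$ and
the elements
$$
\big(\psi(\rho_\theta(\gamma_1),\dots,\rho_\theta(\gamma_m))\big)_\theta,
\qquad\psi\in E[\Gh^m]^{\Gh},\quad\gamma_i\in\Gamma,\quad m\ge1,
$$
where $\Gh$ acts by simultaneous conjugation. These elements form a
$\Gh$-pseudocharacter of $\Gamma$ in the sense of V.~Lafforgue. By Vinberg's
theorem \cite{Vi96}, the ring $E[\Gh^m]^{\Gh}$ is integral over the subring
generated by the traces of words in the faithful representation $\spin$. So
$\T'$ is integral over $\T[1/\ell]$.

By Lemma~\ref{JL}, $\theta_F$ is a continuous character of $\T$. By integrality
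it extends to a homomorphism $\T'\to\Qb$. This gives a $\Gh$-pseudocharacter of
the abstract group $\Gamma$ over an algebraically closed field. Every such
pseudocharacter comes from a semisimple homomorphism $\rho:\Gamma\to\Gh(\Qb)$
(\cite[\S11]{La18}, \cite[Theorem 4.5]{BHKT}).

The representation $\spin\circ\rho$ is semisimple, and its trace is the
composite of $\theta_F$ with a continuous map $\Gamma\to\T$. The matrix
coefficients of a semisimple representation are linear combinations of
translates of its trace. Hence $\rho$ is continuous. Finally
$\tr\sigma\rho(\Fr_p)=\theta_F(h_{\sigma,p})$ for all $\sigma$, so that
$\rho(\Fr_p)_{ss}\in c_p(\theta_F)$.
\end{proof}

\section{The spinor $L$--function of Miyawaki lifts of arbitrary degree}

Call a family $(c_p)_{p\nmid N}$ of semisimple classes in $\Gh(\C)$
\emph{arithmetic} if it has the following three properties.
\begin{enumerate}
\item The numbers $\tr\spin(c_p)$ lie in one number field.
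\item The norms are $\omega(p)p^w$, for a Dirichlet character $\omega$ and an
integer $w$.
\item For every $\ell$ the family comes from a Galois representation as in
Theorem~B.
\end{enumerate}
By Theorem~B the Satake classes of an eigenform are arithmetic.

\begin{proposition}\label{twist}
Let $(c_p)$ and $(c'_p)$ be arithmetic families whose images in $\SO_{2n+1}$
agree for almost all $p$. Then there are an integer $t$ and a Dirichlet
character $\chi$, unramified outside $N$, such that $c_p=\chi(p)p^t\,c'_p$ for
all $p\nmid N$.
\end{proposition}

\begin{proof}
Let $\ell\nmid N$, and let $\rho_\ell$ and $\rho'_\ell$ be the two Galois
representations. Their projections to $\SO_{2n+1}$ are semisimple and have the
same trace. So they are conjugate in $\GL_{2n+1}$, hence in
$\mathrm O_{2n+1}=\SO_{2n+1}\times\{\pm1\}$, hence in $\SO_{2n+1}$. After
conjugation $\rho_\ell=\psi\rho'_\ell$ for a continuous character $\psi$ which
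is unramified outside $N\ell$.

Taking norms gives $\psi(\Fr_p)^2=\omega(p)p^w$ for a Dirichlet character
$\omega$ and an integer $w$. The trace of $\spin\circ\rho'_\ell$ does not vanish
near $1$. Hence for infinitely many $p$ the number
$\psi(\Fr_p)=\tr\spin(c_p)/\tr\spin(c'_p)$ lies in a fixed number field. Only
finitely many primes ramify in that field, so $w=2t$ is even. Thus there is a
Dirichlet character $\chi_\ell$, unramified outside $N\ell$, with
$\chi_\ell^2=\omega$ and
\begin{equation}\label{away}
c_p=\chi_\ell(p)\,p^t\,c'_p\qquad(p\nmid N\ell).
\end{equation}

Let $\ell'\nmid N\ell$ be a second prime, and put
$\delta=\chi_\ell/\chi_{\ell'}$. Then $\delta^2=1$, and $\delta(p)c'_p=c'_p$ for
almost all $p$. Therefore
$$
\spin\circ\rho'_{\ell'}\simeq\delta\otimes(\spin\circ\rho'_{\ell'}).
$$
The left side is unramified at $\ell$. So $\delta$ is unramified at $\ell$, and
so is $\chi_\ell$. Moreover, if $\delta(\ell)=-1$, then $\tr\spin(c'_\ell)=0$.
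By (\ref{sign}) we have $\delta(\ell)c'_\ell=c'_\ell$ in any case. Hence
(\ref{away}) for $\ell'$ shows that (\ref{away}) for $\ell$ also holds at
$p=\ell$. We take $\chi=\chi_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Write the eigenvalues of $f$ as $p^{k-1/2}(\alpha_p+\alpha_p^{-1})$. Let
$(\mu_0;\mu_1,\dots,\mu_r)$ be the parameters of $g$ at $p$. Put $n=r+2d$ and
\begin{equation}\label{param}
c'_p=\Big(\mu_0\,\alpha_p^{-d}p^{d(k-\frac12)};\ \mu_1,\dots,\mu_r,\
\alpha_pp^{d-\frac12},\alpha_pp^{d-\frac32},\dots,\alpha_pp^{\frac12-d}\Big).
\end{equation}
We claim that this family is arithmetic.

The orthogonal representation $\Sym^1\boxtimes\Sym^{2d-1}$ of
$\SL_2\times\SL_2$ lifts to a homomorphism $\xi$ into $\mathrm{Spin}_{4d}$. On
the diagonal matrices with first entries $\alpha$ and $y$ it is given by
$$
\big(\alpha^{-d};\ \alpha y^{2d-1},\alpha y^{2d-3},\dots,\alpha y^{1-2d}\big).
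$$
In particular $\xi(-1,-1)$ is the scalar $(-1)^d$. Hence
$(zA,zB)\mapsto z^d\xi(A,B)$ is a well defined homomorphism to $\GSpin_{4d}$
from the group of pairs in $\GL_2\times\GL_2$ with equal determinant. Apply it
to Deligne's representation $\rho_f$ and to the sum of the two powers of the
cyclotomic character with Frobenius eigenvalues $p^k$ and $p^{k-1}$. Combine the
result with $\rho_g$ by means of the natural map
$$
\GSpin_{2r+1}\times\GSpin_{4d}\longrightarrow\GSpin_{2n+1}.
$$
We obtain a continuous semisimple representation, unramified outside $N\ell$,
with the Frobenius classes (\ref{param}).

Let $\tilde e_i$ be the elementary symmetric functions of
$q^{d-1/2},q^{d-3/2},\dots,q^{1/2-d}$. Since $\tilde e_i=\tilde e_{2d-i}$, we
have the identity of Laurent polynomials
$$
\alpha^{-d}\prod_{i=1}^{2d}\big(1+\alpha q^{i-d-\frac12}\big)
=\sum_{m=0}^d(\tilde e_{d-m}-\tilde e_{d-m-2})
(\alpha^m+\alpha^{m-2}+\dots+\alpha^{-m}).
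$$
Multiply it by $q^{d(k-1/2)}$ and compare monomials. We see that the eigenvalues
of $\spin(c'_p)$ are $p^j$ times the parameters of $g\otimes\Sym^mf$, each pair
$(m,j)$ being taken $b(m,j)$ times. In particular the traces lie in a number
field. The norm of $c'_p$ is $p^{d(2k-1)}\mathcal N(c_p(g))$. This proves the
claim.

Assumption (\ref{st}) says that $c_p(F)$ and $c'_p$ have the same image in
$\SO_{2n+1}$ for almost all $p$. By Proposition~\ref{twist} we have
$c_p(F)=\chi(p)p^tc'_p$ for all $p\nmid N$. The norms give the value of $t$, and
the eigenvalues in $\spin$ give (\ref{sp}).
\end{proof}

\noindent\underline{Applications:}

(1) For $r=d=1$ we obtain, away from $N$,
$$
L(s+t,F)=L(s-k,g\otimes\chi)\,L(s-k+1,g\otimes\chi)\,L(s,g\otimes f\otimes\chi).
$$
Both of Miyawaki's predictions have this shape, with $g=\Delta$ and with $f$ of
weight $20$ for $F_{12}$ and of weight $26$ for $F_{14}$. With Ikeda's formula
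for the standard $L$--function of $F_{12}$ we recover (\ref{heim}).

(2) Let $f$ and $g$ be cuspidal eigenforms of level one, where $g$ has degree
$r$ and even weight $k+d+r$. Suppose that Ikeda's lift $\mathcal F_{f,g}$ of
degree $r+2d$ is not zero. By \cite[Theorem 1.1]{Ik06} it is an eigenvector of
the Hecke algebra of the symplectic group and satisfies (\ref{st}). Write it as
a sum of eigenforms. Each of them has the classes (\ref{param}). So
$\mathcal F_{f,g}$ is an eigenform of the full Hecke algebra, and (\ref{sp})
holds at all primes with $t=0$ and $\chi=1$. This includes the range $k\le d$,
where the weight does not exceed the degree.

(3) The case $d=0$ says that two eigenforms of the same degree with the same
standard Euler factors at almost all primes have the same Satake classes up to a
twist. For elliptic modular forms this is a case of Ramakrishnan's theorem
\cite{Ra00}, which is an ingredient of Heim's proof.

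(4) Let $r\le1$. All symmetric powers of $f$ are automorphic \cite{NT21}, so
(\ref{sp}) is a product of Rankin--Selberg $L$--functions. Hence the spinor
$L$--function of $F$ has a meromorphic continuation to $\C$, in every degree
$r+2d$ and at every level. It satisfies a functional equation once the
Rankin--Selberg factors at $\infty$ and at the divisors of $N$ are inserted.

\subsection{Final remarks}
Heim has to give a separate argument at the primes where the eigenvalue of
$T(p)$ vanishes. For $F_{12}$ these are the possible exceptions to Lehmer's
conjecture. His observation that the sign of $\mu_0$ is then absorbed by the
Weyl group is (\ref{sign}), and we have used it in the same way. In degree $3$
the spinor $L$--function can also be reached by triality. Chenevier and Gan
\cite{CG25} do this for generic Arthur parameters, and for all cusp forms of
level one with $k_3\ge4$. The parameters of Miyawaki lifts with $d\ge1$ are not
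generic.

Several ideas of Section 2 have earlier sources. Evaluation at supersingular
points goes back to Serre \cite{Se96}. It was extended to Siegel modular forms
modulo $\ell$ by Ghitza \cite{Gh04}, and Lemma~\ref{JL} follows the $\ell$-adic
version for elliptic modular forms due to Howe \cite{Ho22}. Congruences to forms
which are supercuspidal at $\ell$ were found by Scholze \cite{Sc18}, by Emerton
and Pa\v sk\=unas \cite{EP20}, and by Fintzen and Shin \cite{FS21}, who use them
to remove local hypotheses in the construction of Galois representations. Those
arguments use types, and no type isolates the Steinberg representation. For this
reason we vary the weight and count with the Euler--Poincar\'e characteristic.
For products of copies of $\SL_2$, a stronger form of Lemma~\ref{kernel} was
proved by Fu \cite{Fu24}.

We prove nothing about the Euler factors at the divisors of $N$, or about the
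restriction of $\rho_F$ to the decomposition group at $\ell$. For general $r$,
Theorem~A reduces the analytic continuation of $L(s,F)$ to that of the functions
$L(s,g\otimes\Sym^mf\otimes\chi)$, which we do not establish.

\end{document}
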